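\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\codim}{\operatorname{codim}}

\title{The classification of isotrivial Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

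\begin{document}

\begin{abstract}
A Lagrangian fibration $X\to\PP^n$ of a compact hyperk\"ahler manifold is isotrivial if its smooth fibers are all isomorphic. The basic examples come from Hilbert schemes of isotrivial elliptic $K3$ surfaces and from generalized Kummer varieties.

We prove that every isotrivially fibered $X$ is of $K3^{[n]}$ or generalized Kummer type, and that if $X$ is projective then it is birational to one of the basic examples. We assume nothing about sections or singular fibers. The main new tool is a formula for the Riemann--Roch polynomial of $X$ as a sum over the strata of the discriminant. It rules out six exceptional monodromy groups, for which $X$ need not a priori be birational to a symplectic quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lagrangian fibrations.}
Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq4$, that is, a simply connected compact K\"ahler manifold with $H^0(X,\Omega^2)$ spanned by a symplectic form $\sigma$. Four kinds are known up to deformation: the Hilbert schemes $Z^{[n]}$ of $K3$ surfaces, the generalized Kummer varieties $K_n(S)$ of abelian surfaces, and O'Grady's two examples.

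By a Lagrangian fibration we mean a surjective holomorphic map
\[
\pi:X\to\PP^n
\]
with connected fibers. Its smooth fibers are Lagrangian abelian varieties. Any smooth base is $\PP^n$ \cite{Hwang}, and a recent preprint shows the same for any normal base \cite{OpenAI,KimNote}.

\begin{definition}
The fibration $\pi$ is \emph{isotrivial} if its smooth fibers are all isomorphic. It is \emph{standard} if a birational map identifies its general fibers with those of one of the following.
\begin{enumerate}
\item The map $Z^{[n]}\to\Sym^n\PP^1$ induced by an isotrivial genus one fibration $Z\to\PP^1$ of a $K3$ surface.
\item The map $K_n(S)\to|(n+1)0_E|$ induced by a surjection $S\to E$ from an abelian surface to an elliptic curve, with connected fibers.
\end{enumerate}
\end{definition}

Kim, Laza, and Martin \cite{KLM} began the classification of isotrivial fibrations. They proved that the smooth fiber is isogenous to a power of an elliptic curve, and they divided the fibrations into two types. In type A the Galois cover trivializing the family is an abelian variety, and in type B it is not. They showed that a fibration of type A with a rational section is standard. Their work leaves open type B, as well as all fibrations without a rational section.

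\subsection{Isotrivial fibrations and their Riemann--Roch polynomials.}
We complete the classification.

\begin{theorem}\label{thm:main}
Let $\pi:X\to\PP^n$ be an isotrivial Lagrangian fibration of a compact hyperk\"ahler manifold. Then $X$ is deformation equivalent to a Hilbert scheme of a $K3$ surface or to a generalized Kummer variety. If $X$ is projective, then $\pi$ is standard.
\end{theorem}

A Lagrangian fibration is either isotrivial or of maximal variation \cite{Bakker}, so we obtain:

\begin{corollary}
If $b_2(X)\neq7,23$, then every Lagrangian fibration of $X$ has maximal variation. In particular this holds for both of O'Grady's deformation types.
\end{corollary}

The monodromy of an isotrivial fibration is a finite complex reflection group $G$. For most $G$ we show that $X$ is birational to a symplectic quotient of a torus or of a power of a $K3$ surface, and we classify these quotients. This method does not apply in type B to the Shephard--Todd groups
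\begin{equation}\label{eq:six}
G_4,\ G_5,\ G_8\ \ (n=2),\qquad G_{25},\ G_{26}\ \ (n=3),\qquad G_{32}\ \ (n=4).
\end{equation}
We exclude them numerically.

Let $q$ be the Beauville--Bogomolov form, and let $P$ be the Riemann--Roch polynomial, so that $\chi(X,L)=P(q(L))$. Let $H=\pi^*\OO(1)$. In \S\ref{sec:cover} we stratify $\PP^n$. To a stratum $\Sigma$ of codimension $c$ we attach rational numbers $\Delta_1,\dots,\Delta_c>1$ and a $c$-dimensional abelian subvariety $A_\Sigma$ of the smooth fiber $F$. For an ample line bundle $L$ on $X$, put
\[
r(\Sigma)=\prod_{i=1}^c\Big(1-\frac1{\Delta_i}\Big),\qquad e(\Sigma)=\chi(A_\Sigma,L),\qquad d=\chi(F,L).
\]

\begin{theorem}\label{thm:RR}
Let $X$ be projective and let $\pi$ be isotrivial. Then
\[
P\big(2q(H,L)\,x\big)=d\sum_{c=0}^nS_c\,\frac{x^{n-c}}{(n-c)!},
\qquad
S_c=\sum_{\codim\Sigma=c}\frac{r(\Sigma)\deg\Sigma}{e(\Sigma)}.
\]
Moreover,
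\begin{equation}\label{eq:sumrule}
\sum_{\codim\Sigma=c}r(\Sigma)\deg\Sigma=\binom{n+1}{c}.
\end{equation}
\end{theorem}

\begin{remark}
For the standard fibration of $K_2(S)$, the discriminant is a sextic with nine cusps. We have $r=\frac12$ along the sextic and $r=\frac13$ at the cusps, in agreement with \eqref{eq:sumrule}. Scale $L$ so that $d=3$. Then $e=2$ along the sextic, and the formula gives $\frac32x^2+\frac92x+3=3\binom{x+2}2$, which is the known polynomial.
\end{remark}

\section{The monodromy cover and its flat coordinates}\label{sec:cover}

\subsection{Preliminaries.}
The degenerate twistor deformations of $X$ have periods $[\sigma]+tH$, and they are fibered over $\PP^n$ with the same fibers \cite{VerbTw}. Let $\kappa$ be a rational class near a K\"ahler class, and put $t=-q(\sigma,\kappa)/q(H,\kappa)$. Since $t$ is small, this deformation is K\"ahler. It is projective by Huybrechts' criterion, and birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}. So it suffices to prove the last sentence of Theorem~\ref{thm:main}.

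From now on $X$ is projective and $\pi$ is isotrivial. We use the following known results.

\begin{enumerate}
\item[(A)] (Matsushita \cite{Mat1,Mat2}.) The map $\pi$ is equidimensional, and $\sigma$ pulls back to zero on any manifold mapping to a fiber. The sheaves $R^i\pi_*\OO_X$ are locally free. The restriction $H^2(X,\QQ)\to H^2(F,\QQ)$ has rank one.

\item[(B)] (Kim--Oguiso--Shinder \cite{KOS}, Kamenova--Verbitsky \cite{KV}.) Outside a subset of codimension two in $\PP^n$, each fiber has a component of multiplicity one. Hence $\pi$ has local sections there.

\item[(C)] (Debarre \cite[\S2]{DJ}, using \cite{NW}.) There is a constant $a$ with $P(-T-a)=(-1)^nP(T)$. If $n=2$, then after rescaling $T$ we have $P=A_X(T^2+4T)+3$, and Guan's bounds \cite{Guan} give $A_X\geq\frac{25}{32}$.

\item[(D)] Suppose that $X$ is birational to $M/\Gamma'$, where $M$ is a smooth projective symplectic variety and $\Gamma'$ is a finite group of symplectic automorphisms. Then $\Gamma'$ and all its stabilizers are generated by symplectic reflections, meaning elements with a fixed component of codimension two. If a stabilizer acts on the tangent space as $U\oplus U^*$, then as a reflection group on $U$ it is a product of groups of the form
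\[
\mathfrak S_{k+1},\qquad G(m,1,k)=\mu_m\wr\mathfrak S_k,\qquad G_4.
\]
We call such a product \emph{admissible}.
\end{enumerate}

Statement (D) combines several theorems. A $\QQ$-factorial terminalization of $M/\Gamma'$ is a minimal model of $X$, so it is smooth \cite{Nam,GLR}. Thus $M/\Gamma'$ has a projective symplectic resolution. The assertions about stabilizers are then those of Verbitsky \cite{VerbOrb}, and of Ginzburg--Kaledin and Bellamy \cite{GK,Bel}. Finally, the stabilizers generate $\Gamma'$ because $M/\Gamma'$ is simply connected.

Our references for reflection groups are \cite{LT} and \cite[Appendix C]{OT}.

\subsection{Flat coordinates.}
Let $B^\circ\subset\PP^n$ be the locus of smooth fibers. The polarized fibers are all isomorphic to one pair $(F,L_F)$, whose automorphism group is finite. As in \cite{KLM}, there is therefore a connected \'etale Galois cover $Y^\circ\to B^\circ$, with group $\Gamma\subset\Aut(F,L_F)$, such that
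\[
\pi^{-1}(B^\circ)=(Y^\circ\times F)/\Gamma .
\]
The group $\Gamma$ may contain translations. Let $\nu:Y\to\PP^n$ be the normalization of $\PP^n$ in $Y^\circ$. Let $\Yt\to Y$ be the canonical resolution \cite{BM}, which is compatible with local analytic isomorphisms and with smooth factors.

Put $A=\Aut^0(F)$, $U=\Lie A$, and $V=U^*$. The \emph{monodromy group} $G$ is the image of $\Gamma$ in $GL(U)$. By (A) and the invariant cycle theorem, $G$ preserves only one Hermitian form up to scale. So $G$ is irreducible.

Pull $\sigma$ back to $\Yt\times F$. For $v\in U$, the form $\iota_v\sigma$ comes from a holomorphic, hence closed, $1$-form on $\Yt$. Local primitives of these forms give a map
\[
z=(z_1,\dots,z_n):Y^\circ\to V,
\]
defined up to translation. It is a local isomorphism because $\sigma$ is nondegenerate. The $z_i$ are the usual action coordinates of the integrable system.

\begin{lemma}\label{lem:flat}
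Let $y\in Y$ have stabilizer $\Gamma_y$.
\begin{enumerate}
\item If $u$ is holomorphic near $\nu(y)$, then each $\partial u/\partial z_i$ is holomorphic near $y$.
\item The map $z$ extends holomorphically near $y$. Normalized by $z(y)=0$, it is a finite $\Gamma_y$-equivariant map of germs.
\item Suppose $y$ is a general point of a prime divisor, and let $m=|\Gamma_y|$. If $m=1$, then $z$ is a local isomorphism. Otherwise a generator of $\Gamma_y$ has a fixed point on $F$ and acts on $V$ as a reflection of order $m\in\{2,3,4,6\}$. In suitable coordinates,
\[
\nu=(w_1^m,w_2,\dots,w_n),\qquad z=(w_1^a,w_2,\dots,w_n),\qquad a\in\{1,m-1\}.
\]
\end{enumerate}
\end{lemma}

We call $\beta=a/m$ the \emph{angle} of the divisor, and we call the branch divisor of $\nu$ the \emph{discriminant}.

\begin{proof}
(1) On a smooth fiber, the Hamiltonian field of $u$ is the constant vector with coordinates $\partial u/\partial z_i$. The flat metric in the class of $L_F$ is the average, over translations, of the restriction of a K\"ahler metric on $X$. So the flat length of this vector is at most its maximal length in $X$, which is locally bounded. Now use the normality of $Y$.

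(2) Let $C\subset\Yt$ be a curve contracted in $Y$. Some subvariety of the graph of $\Yt\times F\dashrightarrow X$ dominates $C\times F$ and maps to a fiber of $\pi$. By (A), $\sigma$ vanishes on $C\times F$, so $dz|_C=0$. Hence the local primitives can be chosen to vanish on the fiber of $\Yt$ over $y$. They then glue and descend to $Y$, and the resulting map is equivariant. By (1), a germ of a curve on which $z$ is constant is contracted by $\nu$. So $z$ is finite.

(3) A generator $\gamma$ of $\Gamma_y$ rotates $w_1$ and fixes $w_2,\dots,w_n$. A local section from (B) gives an equivariant meromorphic map $(Y,y)\dashrightarrow F$. It is holomorphic, since $F$ is a torus. So $\gamma$ fixes a point of $F$, and its linear part has order $m$.

If $m=1$, then (1) shows that the Jacobian matrix of $z$ is invertible. Let $m>1$. Applying (1) to $w_2,\dots,w_n$ shows that $z$ immerses the divisor into $V^\gamma$. So $\gamma$ is a reflection, and we can choose coordinates as stated for some $a$ prime to $m$. Since $\partial(w_1^m)/\partial z_1$ is holomorphic, $a<m$. Since $\gamma$ preserves a lattice in $U$, we have $m\in\{2,3,4,6\}$, and so $a\in\{1,m-1\}$.
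\end{proof}

\subsection{The strata.}
By purity of the branch locus, $\Gamma$ is generated by the inertia groups of divisors, and $\Gamma_y$ is generated by those of the divisors through $y$. Hence $G$ and the image $G_y$ of $\Gamma_y$ are reflection groups. Write
\[
U=U^{G_y}\oplus W_y,
\]
and let $A^y$ and $A_y$ be the corresponding abelian subvarieties of $A$. The generators of $\Gamma_y$ have fixed points on $F$, so $\Gamma_y$ acts trivially on $F/A_y$. Consequently:
\begin{equation}\label{eq:fixedpt}
\text{if $\gamma\in\Gamma_y$ has no eigenvalue $1$ on $W_y$, then $\gamma$ fixes a point of $F$.}
\end{equation}

\begin{lemma}\label{lem:cone}
Let $c=\dim W_y$. The germ $(Y,y)$ is equivariantly a germ of $Y'\times V^{G_y}$, where $Y'=\Spec R$ is finite over $W_y^*$. The ring $R$ has a $\Gamma_y$-invariant grading by $\QQ_{\geq0}$ in which $z$ has degree one. Moreover,
\[
R^{\Gamma_y}=\CC[u_1,\dots,u_c],\qquad \Delta_i:=\deg u_i>1.
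\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flat} and purity, $z$ is branched only over the mirrors of $G_y$. A finite cover of the complement of this arrangement is algebraic. The Euler field and the translations by $V^{G_y}$ lift to the cover and commute with $\Gamma_y$. This gives the product decomposition and the grading.

The ring $R^{\Gamma_y}$ is graded and regular, so it is a polynomial ring. Lemma~\ref{lem:flat}(1) gives $\Delta_i\geq1$. If $\Delta_i=1$, then $du_i$ would be a nonzero constant invariant form on $W_y^*$, and there is none.
\end{proof}

The images of the points with $\dim W_y=c$ therefore form a smooth locally closed subvariety of codimension $c$ in $\PP^n$. Its components are the \emph{strata}. For $\nu(y)\in\Sigma$, the data in Theorem~\ref{thm:RR} are the degrees $\Delta_i$ and $A_\Sigma=A_y$. By $\deg\Sigma$ we mean the degree of the closure.

\section{Computing the Riemann--Roch polynomial}

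\subsection{Overview.}
We compute on the birational model $X'=(\Yt\times F)/\Gamma$, where the holomorphic Lefschetz formula applies. Theorem~\ref{thm:RR} is homogeneous in $L$. So we may replace $L$ by a multiple and assume that $L_F$ descends to a line bundle $L'$ on $X'$. Put
\[
\chi(t,k)=\chi(X,H^t\otimes L^k),\qquad \chi'(t,k)=\chi(X',H^t\otimes L'^k).
\]
Since $\chi(t,k)=P\big(2tk\,q(H,L)+k^2q(L)\big)$, the polynomial we want is $\sum_jx^j\,[t^jk^j]\chi$.

The polynomials $\chi$ and $\chi'$ need not be equal. We first compute the coefficients $[t^jk^j]\chi'$. We then use torus actions near the fibers to show that they equal $[t^jk^j]\chi$.

\subsection{Lefschetz numbers on the cover.}
The polarization identifies $H^b(F,\OO)$ with $\Lambda^bU$. Let $\tilde\nu:\Yt\to\PP^n$ be the composite map. We claim that
\begin{equation}\label{eq:direct}
(R^i\tilde\nu_*\OO\otimes\Lambda^bU)^\Gamma=
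\begin{cases}\Omega^b_{\PP^n},&i=0,\\0,&i>0.\end{cases}
\end{equation}
For $i=0$ the identification is $v\mapsto\iota_v\sigma$. Both sides are reflexive, so it suffices to compare them in the coordinates of Lemma~\ref{lem:flat}(3). There the invariant multiples of $dz_1$ are generated by $w_1^{m-a}dz_1$, which is a constant multiple of $d(w_1^m)$. For $i>0$ the sheaf is torsion. Since $X'$ has rational singularities, it is also a summand of $R^{i+b}\pi_*\OO_X$, so it vanishes by (A).

For $\gamma\in\Gamma$, put $j(\gamma)=\dim U^\gamma$ and $W_\gamma=(1-\gamma)U$. Define
\[
D(\gamma)=\det(1-\gamma\,|\,W_\gamma),\qquad
\ell(\gamma,t)=\sum_i(-1)^i\tr\big(\gamma\,|\,H^i(\Yt,\OO(t))\big).
\]

\begin{lemma}\label{lem:lefschetz}
The polynomial $\ell(\gamma,t)$ has degree at most $j(\gamma)$. If equality holds, then $\gamma$ fixes a point of $F$. For any $G$-invariant function $f$ on subspaces of $U$,
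\[
\frac1{|\Gamma|}\sum_{j(\gamma)=j}f(W_\gamma)\,D(\gamma)\,[t^j]\ell(\gamma,t)
=\frac1{j!}\sum_{\dim\Sigma=j}f(W_y)\,r(\Sigma)\deg\Sigma,
\]
where $y$ denotes a point over $\Sigma$.
\end{lemma}

\begin{proof}
Let $j=j(\gamma)$. The locus $Y^\gamma$ is locally finite over $V^\gamma$, so it has dimension at most $j$. The holomorphic Lefschetz formula then gives the bound on the degree.

At a general point $y$ of a $j$-dimensional component of $Y^\gamma$, the group $\Gamma_y$ fixes the component pointwise. Hence $W_y=W_\gamma$, and \eqref{eq:fixedpt} applies. Conversely, each $\gamma\in\Gamma_y$ with $W_\gamma=W_y$ has such a component through $y$.

Let $\lambda_y(\gamma)$ be the sum of the Lefschetz contributions of the fixed components of $\gamma$ on the resolution $\Yt'$ of $Y'$. These components lie over the vertex, so they are compact. Cutting with $j$ general hyperplanes, we find that the left side of the formula is
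\[
\frac1{j!}\sum_{\dim\Sigma=j}f(W_y)\deg\Sigma\cdot
\frac1{|\Gamma_y|}\sum_{\gamma\in\Gamma_y}\det(1-\gamma\,|\,W_y)\,\lambda_y(\gamma).
\]
Here the terms with zero determinant are omitted.

To evaluate the inner sum, consider the graded trace
\[
\lambda_y(\gamma,s)=\sum_i(-1)^i\tr\big(\gamma s^{\deg}\,|\,H^i(\Yt',\OO)\big).
\]
If $\det(1-\gamma|W_y)\neq0$, then by localization \cite{Tho} this trace is regular at $s=1$, with value $\lambda_y(\gamma)$. Now restrict \eqref{eq:direct} to the slice, and give $W_y$ degree zero, so that $du_i$ has degree $\Delta_i-1$. We obtain
\[
\frac1{|\Gamma_y|}\sum_{\gamma\in\Gamma_y}\det(1-\gamma\,|\,W_y)\,\lambda_y(\gamma,s)
=\prod_i\frac{1-s^{\Delta_i-1}}{1-s^{\Delta_i}}.
\]
As $s\to1$, the right side tends to $r(\Sigma)$.
\end{proof}

We can now prove \eqref{eq:sumrule}. By \eqref{eq:direct} and the Euler sequence,
\[
\frac1{|\Gamma|}\sum_\gamma\det(1-s\gamma\,|\,U)\,\ell(\gamma,t)
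=\int_{\PP^n}\td(\PP^n)\,e^{th}\,\frac{(1-se^{-h})^{n+1}}{1-s}.
\]
Take the coefficient of $(1-s)^jt^j$. On the right we get $\binom{n+1}{j+1}/j!$. On the left, only the elements with $j(\gamma)=j$ contribute. Lemma~\ref{lem:lefschetz} with $f=1$ gives \eqref{eq:sumrule}.

Next we compute the Lefschetz number of $\gamma$ on $(F,L_F^k)$. It is zero if $\gamma$ has no fixed point. Otherwise, let $A^\gamma$ and $A_\gamma$ be the abelian subvarieties tangent to $U^\gamma$ and $W_\gamma$. Put $i=|A^\gamma\cap A_\gamma|$ and $e(W_\gamma)=\chi(A_\gamma,L)$. Then
\[
\chi(A^\gamma,L)\,e(W_\gamma)=i\,d.
\]
The fixed locus consists of $|D(\gamma)|^2/i$ translates of $A^\gamma$. Since $L_F$ descends, each contributes $\chi(A^\gamma,L^k)/\overline{D(\gamma)}$. So the Lefschetz number is $d\,D(\gamma)\,k^{j(\gamma)}/e(W_\gamma)$.

We multiply by $\ell(\gamma,t)$ and average over $\Gamma$. By Lemma~\ref{lem:lefschetz}, the polynomial $\chi'$ involves only monomials $t^ak^b$ with $a\leq b$, and
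\begin{equation}\label{eq:model}
[t^jk^j]\chi'=\frac{d\,S_{n-j}}{j!}.
\end{equation}

\subsection{Translations near a fiber.}
Let $\widehat X$ be the canonical resolution of the graph of $X\dashrightarrow X'$. On $\widehat X$ we have $L=L'(E)$, where no component of the divisor $E$ dominates $\PP^n$.

We show that $E$ contributes nothing by using translations which exist only near a fiber. Bryan uses such local actions to prove the vanishing of weighted Euler characteristics \cite[\S3]{Bryan}. The Chern--Weil argument below is that of Bott \cite{Bott} and Cheeger--Gromov \cite{CG}.

\begin{lemma}\label{lem:action}
Over a neighborhood of $\nu(y)$, the torus $A^y$ acts fiberwise on $\widehat X$, with finite stabilizers.
\end{lemma}

\begin{proof}
Translation by $A^y$ commutes with $\Gamma_y$, so it acts on $X'$ over such a neighborhood, with finite stabilizers. For $v\in U^{G_y}$, the function $\langle z,v\rangle$ descends to $\PP^n$ near $\nu(y)$. Its Hamiltonian field extends $v$ holomorphically over the singular fibers of $X$. The flows have the same periods as on the smooth fibers, so $A^y$ acts on $X$. It therefore acts on the graph and on $\widehat X$.
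\end{proof}

\begin{proposition}\label{prop:compare}
For every $j$, we have $[t^jk^j]\chi=[t^jk^j]\chi'$.
\end{proposition}

\begin{proof}
The case $j=0$ is clear, so let $j>0$. Let $\Pi\subset\PP^n$ be a general linear subspace of codimension $j$, and let $M\subset\widehat X$ be its preimage. Then $\chi(M,L^k)$ is the $j$th difference of $\chi(t,k)$ in $t$. Only monomials $t^ak^b$ with $a\leq b$ occur in $\chi$, so
\[
[k^j]\chi(M,L^k)=j!\,[t^jk^j]\chi.
\]
The same holds for $L'$. Since $L^j-L'^j$ is divisible by $E$, it suffices to prove
\begin{equation}\label{eq:vanish}
\int_M\td(M)\cdot E\cdot\alpha=0\qquad\text{for all }\alpha\in H^{2j-2}(M).
\end{equation}

The subspace $\Pi$ meets only strata of dimension at least $j$. So each torus of Lemma~\ref{lem:action} over $\Pi$ has dimension at least $j$. These tori preserve the components of $E$.

Triangulate $\Pi$ finely and compatibly with the strata. For each simplex, take the open star of its barycenter in the barycentric subdivision. The torus of that barycenter acts over the star, and there we choose invariant Hermitian metrics on $T_M$ and $\OO(E)$. If several stars meet, then their simplices form a chain, and the torus of the smallest simplex is contained in the others. Glue the metrics by a partition of unity on $\Pi$. Near each fiber, the resulting metrics are invariant under one of the tori.

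For a vector field $\xi$ of that action, the endomorphism $\mathcal L_\xi-\nabla_\xi$ is skew-Hermitian and depends complex linearly on $\xi$. It is therefore zero, and so $\iota_\xi$ kills the curvature. Thus $\td(M)\cdot E$ is represented by a form which, at each point, is killed by contraction with $2j$ independent real vectors. Its product with a form of degree $2j-2$ has no top-degree part. This proves \eqref{eq:vanish}.
\end{proof}

Together with \eqref{eq:model}, this completes the proof of Theorem~\ref{thm:RR}.

\begin{corollary}\label{cor:constraint}
If $n=2$, then $dS_1^2\geq\frac{25}4$. If $n\geq3$, then
\begin{equation}\label{eq:cubic}
S_3=S_1S_2-\tfrac13S_1^3.
\end{equation}
\end{corollary}

\begin{proof}
For $n=2$, comparison with (C) gives $A_X=dS_1^2/8$. In general, the polynomial of Theorem~\ref{thm:RR} is a multiple of $(\sum_cS_c\partial_x^c)x^n$. By (C) it becomes even or odd after the shift $e^{-S_1\partial_x}$. The vanishing of the coefficient of $\partial_x^3$ is \eqref{eq:cubic}.
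\end{proof}

\section{The six primitive groups}

In this section we prove the following.

\begin{theorem}\label{thm:six}
The monodromy group $G$ is none of the groups \eqref{eq:six}.
\end{theorem}

Let $\Lambda=H_1(F,\ZZ)\subset U$. Then $e(\Sigma)$ is the covolume of $\Lambda\cap W_y$, and $d$ is the covolume of $\Lambda$.

\subsection{Rank two.}
For $G_4$ and $G_5$, each orbit of root lines is a regular tetrahedron in $\PP(U)=S^2$. For $G_8$ it is an octahedron. So each root line has a conjugate with which it makes an angle $\vartheta$ satisfying $\cos^2\vartheta\in\{\frac13,\frac12\}$. If the lattices in these two lines have covolume $e$, then their sum has covolume $e^2\sin^2\vartheta$. Thus $d\leq\frac23e^2$.

By \eqref{eq:sumrule}, we get $dS_1^2\leq\frac23\cdot3^2=6$. This contradicts Corollary~\ref{cor:constraint}.

\subsection{Local invariants.}
Now let $G$ be $G_{25}$, $G_{26}$, or $G_{32}$. The \emph{type} of a stratum is the parabolic subgroup fixing $U^{G_y}$ pointwise. It contains $G_y$ as a reflection subgroup of the same rank. The proper nontrivial types are as follows, and each forms a single conjugacy class.
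\begin{align*}
G_{25}&:\quad \mu_3;\quad \mu_3^2,\ G_4.\\
G_{26}&:\quad \mu_2,\ \mu_3;\quad \mu_2\times\mu_3,\ G(3,1,2),\ G_4.\\
G_{32}&:\quad \mu_3;\quad \mu_3^2,\ G_4;\quad \mu_3\times G_4,\ G_{25}.
\end{align*}
For a type $\tau$, let $\rho(\tau)$ be the sum of $r(\Sigma)\deg\Sigma$ over the strata of that type.

A divisor of angle $\beta$ has $r=1-\beta$. Suppose that $G_y=G_1\times G_2$ acts on $W_y=W_1\oplus W_2$. By \eqref{eq:direct}, the cotangent bundle of $\Spec R^{\Gamma_y}$ is then the direct sum of two subbundles, and both are integrable. So the map
\[
\Spec R^{\Gamma_y}\to W_1^*/G_1\times W_2^*/G_2
\]
is a product of two graded maps, and $r$ is the product of the corresponding factors.

\begin{lemma}\label{lem:G4}
Consider a stratum of type $G_4$, or a factor of type $G_4$ in a product. In the transverse plane, let $f$ and $f^*$ be reduced equations for the parts of the discriminant with angles $\frac23$ and $\frac13$. Then one of the following holds.
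\[
\begin{array}{c|c|l}
(\Delta_1,\Delta_2)&r&\text{discriminant}\\\hline
(4,6)&5/8&f^*\text{ is a cusp}\\
(2,4)&3/8&f\text{ and }f^*\text{ meet with multiplicity }2\\
(2,2)&1/4&f\text{ is three lines}\\
(4/3,2)&1/8&f\text{ is a cusp}
\end{array}
\]
\end{lemma}

\begin{proof}
Any two reflections of $G_4$ with different mirrors generate it, so the local group is all of $G_4$. Its basic invariants give a finite map $(I_4,I_6):\Spec\CC[u_1,u_2]\to\CC^2$, with components of degrees $4$ and $6$. The mirrors map to the curve $I_4^3=I_6^2$. By Lemma~\ref{lem:flat}(3) the map is \'etale off this curve, so $I_4$ and $I_6$ are square-free.

One of $I_4,I_6$ is nonzero on each coordinate axis. Hence
\[
\Delta_i\in\{\tfrac43,2,4\}\cup\{\tfrac65,\tfrac32,3,6\}.
\]
Suppose that $\Delta_2$ lies in the second set. Then $u_1$ divides $I_4$ exactly once, so $\Delta_1=4-k\Delta_2$ for an integer $k\geq0$. This forces $\Delta_1=4$. In the same way $u_2$ then divides $I_6$ exactly once, which forces $\Delta_2=6$.

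Suppose instead that both degrees lie in the first set and $\Delta_1\neq2$. Then $\Delta_2=6-k\Delta_1$, which forces $\Delta_2=2$. This gives the four pairs, up to order.

By Lemma~\ref{lem:flat}(3), we have $I_4^3-I_6^2=f^*f^2h^3$, with $f,f^*,h$ square-free and pairwise coprime. The Jacobian of $(I_4,I_6)$ is a constant multiple of $fh^2$. Therefore
\[
\deg f+2\deg h=10-\Delta_1-\Delta_2,\qquad \deg f^*+2\deg f+3\deg h=12.
\]
The curve $ff^*=0$ is neither smooth nor a node, because the fundamental group of its complement surjects onto $G_4$. For the four pairs, the only remaining values of $(\deg f,\deg f^*)$ are $(0,12)$, $(4,4)$, $(6,0)$, and $(4,0)$. These give the last column.
\end{proof}

In particular,
\begin{equation}\label{eq:integral}
\rho(G_4)\in\ZZ[\tfrac12],\qquad 3\rho(\mu_3\times G_4)\in\ZZ[\tfrac12].
\end{equation}

\subsection{The lattices.}
Let $\omega=e^{2\pi i/3}$ and $\theta=\sqrt{-3}$. The groups $G_{25}$ and $G_{32}$ are generated by $n$ conjugate reflections of order three. Their roots $\alpha_1,\dots,\alpha_n$ have norm $3$. Adjacent roots satisfy $|\langle\alpha_i,\alpha_{i+1}\rangle|^2=3$, and the other pairs are orthogonal. The Gram determinants of chains of length $1,2,3,4$ are $3,6,9,9$. The group $G_{26}$ contains $G_{25}$.

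Equation \eqref{eq:cubic} is unchanged by rescaling the metric. So we may assume that $\Lambda\cap\CC\alpha_i=\ZZ[\omega]\alpha_i$, and we may measure covolumes by Hermitian Gram determinants. Invariance under the generators gives
\[
\Lambda_0:=\bigoplus_i\ZZ[\omega]\alpha_i\ \subset\ \Lambda\ \subset\
\Lambda_1:=\{v:\langle v,\alpha_i\rangle\in\theta\ZZ[\omega]\text{ for all }i\}.
\]
The covolumes of $\Lambda_0$ and $\Lambda_1$ are $9$ and $3^n/9$.

For $n=4$ we conclude that $\Lambda=\Lambda_0$. The five types of $G_{32}$, in the order listed, have $e=3,9,6,18,9$.

For $n=3$ the lattice is $\Lambda_0$ or $\Lambda_1$. Take the roots $\theta e_1$, $(1,1,1)$, $\theta e_2$, so that $G_{26}$ is generated by $G_{25}$ and a transposition of coordinates. Inside $\ZZ[\omega]^3$ we have
\[
\Lambda_0=\{x_1\equiv x_2\equiv x_3\bmod\theta\},\qquad
\Lambda_1=\{x_1+x_2+x_3\equiv0\bmod\theta\}.
\]
The values of $e$ are:
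\[
\begin{array}{c|c|cc}
\text{type}&W_y&\Lambda_0&\Lambda_1\\\hline
\mu_3&\langle e_1\rangle&3&3\\
\mu_2&\langle e_1-e_2\rangle&6&2\\
G_4&\{x_1=x_2\}&6&6\\
\mu_3^2\text{ or }G(3,1,2)&\langle e_1,e_2\rangle&9&3\\
\mu_2\times\mu_3&\langle e_1-e_2,e_3\rangle&18&6\\
G&U&9&3
\end{array}
\]
By \eqref{eq:sumrule}, $S_3=\frac49$ for $\Lambda_0$ and $S_3=\frac43$ for $\Lambda_1$.

\subsection{The groups $G_{25}$ and $G_{32}$.}
Write $\rho=\rho(G_4)$. We use \eqref{eq:sumrule} to eliminate one type in each codimension.

For $G_{25}$ we have $S_1=\frac43$. If $\Lambda=\Lambda_0$, then $S_2=\frac23+\frac\rho{18}$, and \eqref{eq:cubic} gives $\rho=\frac{14}3$. If $\Lambda=\Lambda_1$, then $S_2=2-\frac\rho6$, and \eqref{eq:cubic} gives $\rho=\frac{22}9$. Both values contradict \eqref{eq:integral}.

For $G_{32}$, put $\rho'=\rho(\mu_3\times G_4)$. Then
\[
S_1=\frac53,\qquad S_2=\frac{10}9+\frac\rho{18},\qquad S_3=\frac{10}9-\frac{\rho'}{18}.
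\]
Equation \eqref{eq:cubic} becomes $15\rho+9\rho'=130$. By \eqref{eq:integral} the left side lies in $3\ZZ[\frac12]$, which is a contradiction.

\subsection{The group $G_{26}$.}
Put $w=\rho(\mu_2)$ and $\rho'=\rho(\mu_2\times\mu_3)$.

\begin{lemma}\label{lem:G26}
We have $w\in\{1,2,3\}$ and $\rho'\in\frac12\ZZ$.
\end{lemma}

\begin{proof}
The character $\det^3$ defines a double cover of $\PP^3$ branched along the divisors of type $\mu_2$. Their total degree $2w$ is therefore even. Reflections of both orders are needed to generate $G_{26}$, so $w$ and $\rho(\mu_3)=4-w$ are positive.

Let $C$ be a component of a general plane section of the divisors of type $\mu_2$. Let $\widetilde C$ be the normalization of a component of $\nu^{-1}(C)$. Its inertia group acts on $V$ by a reflection $s$ of order two, and its stabilizer in $\Gamma$ acts through the centralizer of $s$. Let $\mu(g)$ be the eigenvalue of $g$ on the root line of $s$. Then
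\[
\psi(g)=\det(g)^2\mu(g)^{-4}
\]
is a character of the Galois group of $\widetilde C$ over the normalization of $C$. Its values on the local monodromies have product $1$.

The centralizer of $s$ in $G(3,1,2)$ is generated by $s$ and the scalars on its plane, and $\psi$ is trivial on these. At a point of type $\mu_2\times\mu_3$, the transverse flat coordinates are $(u_1^{1/2},u_2^\beta)$ and $C=\{u_1=0\}$. There $\psi$ takes the value $e^{4\pi i\beta}$.

Since $3\beta\in\ZZ$, it follows that the sum of the angles $\beta$ over these points is an integer. Summing over $C$ gives $\rho'=\frac12\sum(1-\beta)\in\frac12\ZZ$.
\end{proof}

From the table,
\begin{align*}
\Lambda_0&:\qquad S_1=\frac{8-w}6,\qquad S_2=\frac23+\frac{\rho-\rho'}{18},\\
\Lambda_1&:\qquad S_1=\frac{8+w}6,\qquad S_2=2-\frac{\rho+\rho'}6.
\end{align*}
By \eqref{eq:cubic}, the number $S_3/S_1=S_2-\frac13S_1^2$ lies in $\ZZ[\frac16]$. So $w=2$ for $\Lambda_0$, and $w=1$ for $\Lambda_1$.

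For $\Lambda_1$, equation \eqref{eq:cubic} gives $\rho+\rho'=\frac{13}6$. This contradicts \eqref{eq:integral} and Lemma~\ref{lem:G26}.

For $\Lambda_0$, it gives $\rho=2+\rho'\geq2$. Let $k$ and $k^*$ be the degrees of the parts of the discriminant with angles $\frac23$ and $\frac13$. Since $\rho(\mu_3)=2$, we have $k+2k^*=6$. The $\delta$-invariants of a reduced plane curve of degree $k$ add up to at most $\binom k2$. So Lemma~\ref{lem:G4} and B\'ezout's theorem give
\[
\rho\leq\frac18\binom k2+\frac3{16}kk^*+\frac58\binom{k^*}2.
\]
For $k^*=0,1,2,3$, the right side equals $\frac{15}8,\frac32,\frac32,\frac{15}8$. Each is less than $2$. This proves Theorem~\ref{thm:six}. \qed

An irreducible reflection group preserving a lattice has a rational or imaginary quadratic character field. So the Shephard--Todd classification and Theorem~\ref{thm:six} give the following.

\begin{corollary}\label{cor:groups}
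Either every reflection in $G$ has order two, or $G$ is one of
\[
G(3,1,n),\qquad G(4,1,n),\qquad G(6,1,n),\qquad G(6,2,n).
\]
\end{corollary}

\section{Torus quotients}

\begin{proposition}\label{prop:torus}
Suppose that $X$ is birational to $T/\Gamma'$, where $T$ is a symplectic abelian variety and $\Gamma'$ is a finite group of symplectic automorphisms. Suppose also that the general fiber of $\pi$ pulls back to a union of translates of an abelian subvariety. Then $\pi$ is standard.
\end{proposition}

After dividing $T$ by the translations in $\Gamma'$, we have $\Gamma'=G$, acting by affine maps with linear part $U\oplus U^*$. We first show that the action has a fixed point, which replaces the rational section of \cite{KLM}. We then determine the lattice.

\subsection{Finding a fixed point.}
Call $g\in G$ \emph{elliptic} if it has no eigenvalue $1$ on $U$. Such an element fixes a point of $T$, so by (D) it lies in an admissible subgroup. We note that the eigenvalues in $\mathfrak S_{k+1}$ have order at most $k+1$, and those in $G(m,1,k)$ have order at most $mk$.

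\begin{lemma}\label{lem:coxeter}
The group $G$ is $\mathfrak S_{n+1}$, or $G(m,1,n)$ with $m\in\{2,3,4,6\}$. Every point of $T$ fixed by a Coxeter element is fixed by $G$.
\end{lemma}

\begin{proof}
Suppose first that all reflections have order two. Then admissible subgroups are real, so elliptic elements have real trace. By Steinberg's theorem the representations $\Lambda^bU$ are irreducible and pairwise distinct. Hence
\[
\sum_b(-1)^b\langle\Lambda^bU,U^*\rangle
=\frac1{|G|}\sum_g\det(1-g)\tr(g)
=\sum_b(-1)^b\langle\Lambda^bU,U\rangle=-1.
\]
So $U^*\cong\Lambda^bU$ for some $b$. Comparing the action of a reflection gives $b=1$. Thus $G$ is real, and since it preserves a lattice it is a Weyl group.

A Coxeter element is elliptic and has an eigenvalue whose order is the Coxeter number $h$. So $h\leq2n$. If $G$ is simply laced, then admissible subgroups have only symmetric groups as factors, and $h\leq n+1$. This leaves $\mathfrak S_{n+1}$ and $G(2,1,n)$.

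Otherwise $G$ is one of the four groups in Corollary~\ref{cor:groups}. Their reflections of order three commute, so $G_4$ does not occur as a factor of a subgroup. The group $G(6,2,n)$ contains the elliptic element
\[
(x_1,\dots,x_n)\mapsto(\zeta_6x_{n-1},x_1,\dots,x_{n-2},\zeta_6x_n),
\]
which has an eigenvalue of order $6(n-1)$. The reflections of this group have order at most $3$, so $6(n-1)\leq3n$. Hence $n=2$ and the admissible subgroup is $G(3,1,2)$. But the element is then the scalar $\zeta_6$, which does not lie in $G(3,1,2)$. So $G\neq G(6,2,n)$.

Finally, a Coxeter element of $\mathfrak S_{n+1}$ or $G(m,1,n)$ has an eigenvalue of order $n+1$ or $mn$ respectively. By the same bounds, the only admissible subgroup containing it is $G$.
\end{proof}

\subsection{Determining the lattice.}
Take a fixed point as the origin, and write $T=(U\oplus U^*)/N$. Let $c=s_1\cdots s_n$ be a Coxeter element.

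For $\lambda\in N$, the point $v=(1-c)^{-1}\lambda$ of $T$ is fixed by $c$, and hence by $G$. So $(1-s_i)v\in N$ for all $i$. The identity
\[
\lambda=\sum_is_1\cdots s_{i-1}(1-s_i)v
\]
now shows that $N$ is generated by its intersections with the images of $1-s$, for the reflections $s\in G$.

If $G=\mathfrak S_{n+1}$, these intersections are $N_1\otimes(e_i-e_j)$ for a single lattice $N_1\subset\CC^2$. Put $S=\CC^2/N_1$. Then $T$ is the kernel of the sum map $S^{n+1}\to S$, and $X$ is birational to $K_n(S)$.

Let $G=G(m,1,n)$, acting on $(\CC^2)^n$, and let $\zeta$ generate $\mu_m\subset SL_2(\CC)$. Put
\[
N_1=\{v:ve_1\in N\},\qquad N_2=\{v:v(e_1-e_2)\in N\},\qquad S=\CC^2/N_2.
\]
Then $(1-\zeta)N_2\subset N_1\subset N_2$, and
\[
N=\Big\{x\in N_2^n:\sum x_i\in N_1\Big\}.
\]
If $N_1=N_2$, then $T/G=\Sym^n(S/\mu_m)$. So $X$ is birational to $Z^{[n]}$, where $Z$ is the $K3$ surface resolving $S/\mu_m$.

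Suppose that $N_1\neq N_2$. Then $m\neq6$; let $p$ be the prime dividing $m$. Multiplication by $1-\zeta$ gives a surjection
\[
\varphi:S^\zeta\to N_2/N_1.
\]
Here $S^\zeta$ is $(\ZZ/2)^4$, $(\ZZ/3)^2$, or $(\ZZ/2)^2$, for $m=2,3,4$ respectively.

Consider a point of $T$ whose first two or three coordinates $x_i$ are distinct elements of $S^\zeta\setminus\ker\varphi$, and whose other coordinates are general. Its stabilizer consists of the diagonal elements $(\zeta^{k_i})$ in those coordinates with
\[
\sum k_i\varphi(x_i)=0.
\]
The reflections in it have $p\mid k_i$. So by (D), no such relation has all $k_i$ prime to $p$. But such a relation exists in each of the following cases.
\begin{itemize}
\item If $\varphi$ is not injective, take $\varphi(x_1)=\varphi(x_2)$.
\item If $\varphi$ is bijective and $m=3$, take $x_2=-x_1$.
\item If $\varphi$ is bijective, $m$ is even, and $n\geq3$, take $x_1+x_2+x_3=0$.
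\end{itemize}

So $n=2$, the map $\varphi$ is bijective, and $m$ is even. If $m=4$, a point with $x_1=x_2\neq0$ has stabilizer $G(4,2,2)$, which is not admissible. If $m=2$, then
\[
N=N_2(e_1-e_2)\oplus N_2(e_1+e_2).
\]
Exchanging the two classes of reflections returns us to the case $N_1=N_2$.

In every case, the tangent space to the fibers is an $n$-dimensional subrepresentation of $U\oplus U^*$. It is therefore induced by a line in $\CC^2$, which is tangent to an elliptic curve in $S$. So $\pi$ is standard, and Proposition~\ref{prop:torus} is proved. \qed

\section{Reduction to quotients}

We now prove Theorem~\ref{thm:main}.

Suppose first that every reflection in $G$ has order two. Then $a=1$ in Lemma~\ref{lem:flat}(3) for every branch divisor. By purity, $z$ is everywhere a local isomorphism. So $Y$ is smooth with trivial cotangent bundle, and it is an abelian variety. Proposition~\ref{prop:torus} applies with $T=Y\times F$.

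By Corollary~\ref{cor:groups}, we may assume from now on that $G$ is a group of monomial matrices.

\subsection{A product cover.}

\begin{lemma}\label{lem:product}
Over $\PP^n$, the variety $X$ is birational to a symplectic quotient $M/\Gamma'$. Here $M$ is either an abelian variety as in Proposition~\ref{prop:torus}, or a power $Z^n$ of a $K3$ surface with rational double points. In the second case, $\Gamma'$ permutes the factors transitively.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the kernel of $\Gamma\to\mathfrak S_n$. Let $X_0\to X$ be the finite cover birational to $(Y\times F)/\Gamma_0$, and let $E\subset X$ be its branch divisor. Each component of $E$ dominates a divisor $D\subset\PP^n$ whose monodromy is a nondiagonal reflection. Such a reflection has order two, so $a=1$ along $D$.

It follows that $\sigma^n$ does not vanish along $\nu^{-1}(D)\times F$. Moreover, $\Gamma$ acts freely at the general point of this divisor. Its image therefore has discrepancy zero over $X$, so it is a divisor on $X$. It dominates $D$ and is not contained in $E$.

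Thus $E$ is very exceptional over $\PP^n$ in the sense of \cite{Birkar}. By \cite[Theorem 1.8]{Birkar}, a $(K_X+\varepsilon E)$-minimal model program over $\PP^n$ terminates and contracts $E$. The resulting variety $\overline X$ has canonical singularities and trivial canonical class. The cover of $\overline X$ induced by $X_0$ is quasi-\'etale, that is, \'etale in codimension one.

By the singular Beauville--Bogomolov theorem \cite{HP}, some further quasi-\'etale cover is a product $T\times\prod Z_i$. Here $T$ is abelian and, since the product is symplectic, the $Z_i$ are irreducible symplectic varieties.

Let $x_1,\dots,x_n$ be the linear coordinates on $F$ dual to the $z_i$. The forms $dz_i\wedge dx_i$ are $\Gamma_0$-invariant. So the cover carries $n$ reflexive $2$-forms of rank two whose product is nonzero. Each is the sum of a form on $T$ and multiples of the symplectic forms of the $Z_i$. Hence every $Z_i$ is a surface.

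The smooth locus of each $Z_i$ has finite fundamental group \cite{Campana}, and we may assume that it is simply connected. Every further quasi-\'etale cover then has the same shape. So we may take the cover $M\to\overline X$ to be Galois, with group $\Gamma'$.

The group $\Gamma'$ respects the product decomposition and permutes the $Z_i$. It preserves only one $2$-form up to scale. So either $M=T$, or $M=Z^n$ with the factors permuted transitively. In the first case, the components of a general fiber of $T\to\PP^n$ are \'etale over $F$. They are therefore translates of an abelian subvariety.
\end{proof}

\subsection{Powers of a $K3$ surface.}
It remains to treat $M=Z^n$. Divide by the normal subgroup generated by the elements which act on only one factor, and resolve the resulting surface. We may then assume that $Z$ is a smooth $K3$ surface and that no nontrivial element of $\Gamma'$ acts on only one factor.

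The pullback of $H$ to $Z^n$ is a sum of conjugate semiample classes from the factors, and it has numerical dimension $n$. So $Z^n\to\PP^n$ factors through the $n$th power of a genus one fibration $Z\to\PP^1$. This fibration is isotrivial.

By (D), the group $\Gamma'$ is generated by symplectic reflections, and each of these now exchanges two factors. After changing the identifications of the factors, we have $\Gamma'=\Gamma_0'\rtimes\mathfrak S_n$ with $\Gamma'_0\subset\Aut(Z)^n$. Let $K\subset\Aut(Z)$ be the projection of $\Gamma_0'$ to a factor. If $K=1$, then $\pi$ is standard. So assume that $K\neq1$.

Every reflection has the form $(x_i,x_j)\mapsto(gx_j,g^{-1}x_i)$ with $g\in K$. Hence (D) implies:
\begin{equation}\label{eq:orbits}
\text{a point with coordinates in distinct $K$-orbits has trivial stabilizer.}
\end{equation}
A nontrivial symplectic automorphism of $Z$ of finite order has at least two fixed points. It has exactly eight if its order is two, and six if its order is three \cite{Nik}.

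Let $n\geq3$. The commutator of $(g,g^{-1},1,\dots)$ and $(h,1,h^{-1},\dots)$ acts on only one factor, so it is trivial. It follows that $K$ is abelian and that
\[
\Gamma_0'=\{(k_1,\dots,k_n)\in K^n:k_1\cdots k_n=1\}.
\]
By \eqref{eq:orbits}, $\Fix(k)$ is a single $K$-orbit for each $k\neq1$. Fix such a $k$. Since this orbit has at least two points, some $l\in K$ acts nontrivially on it. Then $\Fix(k)$, $\Fix(l)$, and $\Fix(kl)$ are three distinct orbits. The element $(k,l,(kl)^{-1},1,\dots)$ now contradicts \eqref{eq:orbits}.

Let $n=2$. Each $k\neq1$ in $K$ occurs in a pair $(k,k')\in\Gamma_0'$ with $k'\neq1$. By \eqref{eq:orbits}, $\Fix(k)$ lies in a single $K$-orbit. We use the following lemma, which is proved in the next subsection.

\begin{lemma}\label{lem:K3}
Let $K\neq1$ be a finite group of symplectic automorphisms of a $K3$ surface $Z$, preserving an isotrivial genus one fibration. Suppose that $\Fix(k)$ lies in a single $K$-orbit for each $k\neq1$. Then there are four singular fibers, all of type $I_0^*$.
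\end{lemma}

The components of multiplicity one in these fibers are sixteen disjoint $(-2)$-curves, permuted by $K$. So $Z$ is the Kummer surface of an abelian surface $S$, and the elements of $K$ lift to $S$. Proposition~\ref{prop:torus} applies with $T=S^2$. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Lemma~\ref{lem:K3}.}
Suppose that the conclusion fails. Let $K_0$ be the kernel of the action on the base, and put $\overline K=K/K_0\subset PGL_2(\CC)$.

All singular fibers are additive. The group $K_0$ acts by torsion sections of the Jacobian fibration, so it embeds in the component group of each singular fiber. A nontrivial element of $K_0$ has no fixed point on a smooth fiber. By the topological Lefschetz formula, it has one on each singular fiber. So if $K_0\neq1$, the singular fibers form one orbit, and their common Euler number divides $24$. This leaves three cases:
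\begin{itemize}
\item $K_0=1$;
\item $|K_0|=3$, with fibers of type $IV$ or $IV^*$;
\item $|K_0|=2$, with eight fibers of type $III$.
\end{itemize}

In each case we find an element $g\in K$ of even order with two properties. Its image generates the stabilizer in $\overline K$ of a point of $\PP^1$, and the involution $k\in\langle g\rangle$ does not lie in $K_0$.

If $K_0=1$, then $K$ is not cyclic, since a generator would have two fixed points in different orbits. So $|K|$ is even. If $|K_0|=3$, then $\Fix(K_0)$ is an orbit of length six, and again $|K|$ is even. In both cases, we take $g$ to be a lift of a generator of a stabilizer of even order.

If $|K_0|=2$, then $\overline K$ has an orbit of length eight. So $\overline K$ is cyclic of order $8$, dihedral of order $8$ or $16$, or $\mathfrak S_4$. The stabilizers on that orbit have order at most three, while some other stabilizer has order divisible by four. Let $g$ lift a generator of the latter. The fixed points of $g$ lie on smooth fibers, so $k\notin K_0$.

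The eight fixed points of $k$ lie on two fibers. By hypothesis they also lie in the orbit of a fixed point $x$ of $g$. The stabilizer of $x$ surjects onto the stabilizer in $\overline K$ of its image in $\PP^1$. So this orbit meets each fiber in at most $|K_0|$ points. Thus $8\leq2|K_0|\leq6$, a contradiction. \qed

\end{document}
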